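# Asymptotically conical $G_2$-manifolds with inhomogeneous nearly Kähler links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete, asymptotically conical metrics with holonomy $G_2$ whose links are inhomogeneous nearly Kähler structures on $S^6$ and on $S^3\times S^3$. The metrics have cohomogeneity two. Each contains a chain of associative and coassociative spheres whose volumes can be prescribed freely. The construction is not perturbative: the torsion-free condition becomes a conformally invariant elliptic system for two functions on a half-plane, which we solve globally. We also show that the intersections of the spheres force a slow rate of convergence to the cone, given by an eigenvalue contributing to the Hitchin index of the link.

## 1. Introduction

Let $(\Sigma^6,\omega,\rho)$ be a closed nearly Kähler manifold, so that $\varphi_C=r^2dr\wedge\omega+r^3\rho$ is a torsion-free $G_2$-structure on the cone over $\Sigma$. A complete $G_2$-manifold $(M,\varphi)$ is *asymptotically conical* (AC), with link $\Sigma$ and rate $\nu<0$, if its end can be identified with that of the cone so that
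$$|\nabla^j(\varphi-\varphi_C)|=O(r^{\nu-j})\qquad\text{for all } j\ge0 .$$
Such manifolds are the local models for smoothing conical singularities. Their deformation theory, due to Karigiannis and Lotay [KL20], involves the spaces of coclosed primitive $(1,1)$-forms
$$\mathcal E(s)=\{\beta\in\Omega^2_8(\Sigma)\mid d^*\beta=0,\ \Delta\beta=s\beta\}.$$
An element of $\mathcal E((\nu+3)(\nu+4))$ is an infinitesimal deformation of the cone of order $\nu$. The *Hitchin index* $\sum_{0<s<12}\dim\mathcal E(s)$ counts those with $-3<\nu<0$.

The AC $G_2$-manifolds in the literature are those of Bryant and Salamon [BS89] and of Foscolo, Haskins and Nordström [FHN21]. They have cohomogeneity one, locally homogeneous links and rate at most $-3$, and they are rigid up to scale.

Foscolo and Haskins [FH17] found inhomogeneous nearly Kähler structures on $S^6$ and $S^3\times S^3$, of cohomogeneity one under $G=\mathrm{SU}(2)^2$. Solé-Farré [SF24] proved that the second has positive Hitchin index. Two questions arise. Can an inhomogeneous $G_2$-cone be smoothed? Are the deformations counted by the index realised by complete metrics? We answer both affirmatively.

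**Theorem** (Thms. 6.3 and 7.3). *For $k=3$, consider the chain of spheres $(S^4,S^3)$, and for $k=4$ the chain $(S^3,S^4,S^3)$. Assign any positive volume to each sphere. Then there is a simply connected AC manifold $M_k$ with holonomy $G_2$ and a cohomogeneity two action of $G$, such that:*

1. *$M_k$ deformation retracts onto the chain, in which consecutive spheres meet transversally at one point;*
2. *the $3$-spheres are associative, the $4$-sphere is coassociative, and they have the assigned volumes;*
3. *the link is an inhomogeneous, $G$-invariant nearly Kähler structure, on $S^6$ if $k=3$ and on $S^3\times S^3$ if $k=4$.*

The volumes are periods of $\varphi$ and $*\varphi$, so each case gives uncountably many non-homothetic metrics.

**Theorem** (Thm. 7.4). *Let $M$ be $M_3$, or $M_4$ with $3$-spheres of equal volume. The optimal rate $\nu$ of $M$ lies in $(-3,0)$, and $(\nu+3)(\nu+4)$ is an eigenvalue contributing to the Hitchin index of the link.*

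Foscolo and Haskins conjecture that their two structures are the only simply connected inhomogeneous ones of cohomogeneity one. Under that conjecture, our links are exactly theirs. We do not address the conjecture. We also do not use their existence theorem, of which the construction gives a new proof.

The orbit space of $M_k$ is a half-plane. Its boundary is divided by $k$ fixed points into edges, over which the orbits are alternately $S^2$ and $S^3$. Section 2 reduces the problem to an elliptic system, and Section 3 solves it with the boundary orbits held at a small positive size. As this size tends to zero, each boundary point either carries a smooth singular orbit (Section 4) or has conical blow-ups (Section 5). The main danger is the singular cone $\mathbb R\times(\text{conifold})$. Section 6 excludes it at all scales with a barrier, which exists because the chain is short. Section 7 treats the rate.

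Several ingredients are adapted from elsewhere. The ansatz follows Donaldson's description of coassociative fibrations [Don17], and uses multi-moment maps as coordinates, as in [MS19]. Lemma 4.1 is modelled on De Silva and Savin [DS20]. The barrier comes from Ward's solutions of the Toda equation [War90]. The three-annulus argument is that of Simon and of Cheeger and Tian [CT94]. Topological consequences of the scaling deformation of an AC manifold were found in [KL20, Sch22].

## 2. Cohomogeneity two $G_2$-structures

The principal orbit is $N_{1,1}=G/\triangle\mathrm U(1)$. It carries the invariant Sasaki–Einstein forms $\eta,\omega_1,\omega_2,\omega_3$ and an anti-self-dual form $\omega_0$, with
$$d\eta=-2\omega_1,\qquad d\omega_2=3\eta\wedge\omega_3,\qquad d\omega_3=-3\eta\wedge\omega_2,\qquad d\omega_0=0 .$$
The wedge product makes $(\omega_0,\dots,\omega_3)$ an orthonormal basis of $\mathbb R^{1,3}$.

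We write $z=X+iY$, $\mathbb H=\{Y>0\}$ and $D_r^+=\{|z|<r\}\cap\mathbb H$. On functions, $\Delta=\operatorname{div}\nabla$. We use the similarity principle [Vek62]: if $|\bar\partial h|\le C|h|$ on a disc, then $h$ is $e^s$ times a holomorphic function, with $s$ bounded in Hölder norm.

### 2.1 Local torsion-free conditions

For positive functions $P,Q$ of $z$, set
$$a=P+Q,\quad b=P-Q,\quad A=\frac1{2P},\quad B=\frac1{3Q},\quad D=|\nabla a|-|\nabla b|,\quad N=\frac{D^2}4,$$
$$p=P^{1/2},\quad \mu=Q^{1/3},\quad \lambda=p/\mu,\quad \kappa=\mu/\lambda,\quad V=p\mu,\quad W=V^{1/5}.$$
Thus $P/Q=\lambda/\kappa$ and $V=\lambda^3\kappa^2$. We call $(P,Q)$ a *solution* if
$$\Delta a=\tfrac12(B+A)D|\nabla a|,\qquad \Delta b=\tfrac12(B-A)D|\nabla b|,\qquad D>0, \tag{2.1}$$
and either $b\equiv0$ or $\nabla b$ has no zeros. The two equations are equivalent to
$$\Delta P=B\,\nabla P\cdot\nabla Q+AN,\qquad \Delta Q=A\,\nabla P\cdot\nabla Q+BN. \tag{2.2}$$
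They are invariant under conformal changes of $z$ and under $(P,Q)\mapsto t(P,Q)$. Note that $N$ is at most each of $|\nabla P|^2$, $|\nabla Q|^2$ and $\nabla P\cdot\nabla Q$.

Suppose $b\not\equiv0$, on a simply connected domain. Define $\tau>0$, $\theta$, $F$ and $e^1,e^2$ by
$$2ia_z=e^{\tau+i\theta}F,\qquad 2ib_z=-e^{-\tau-i\theta}F,\qquad e^1+ie^2=F\,dz .$$
Then $N=|F|^2\sinh^2\tau$, and
$$\begin{aligned}dP&=\cosh\tau\sin\theta\,e^1+\sinh\tau\cos\theta\,e^2,\\ dQ&=\sinh\tau\sin\theta\,e^1+\cosh\tau\cos\theta\,e^2.\end{aligned} \tag{2.3}$$
Equations (2.1) become
$$\bar\partial\log F=\tfrac12\sinh\tau\,(B\sin\theta+iA\cos\theta)\bar F,\qquad \bar\partial(\tau+i\theta)=\tfrac12\sinh\tau\,(A\sin\theta+iB\cos\theta)\bar F.$$
The second says that
$$d\tau+*d\theta=Z:=\sinh\tau\,(A\sin\theta\,e^1+B\cos\theta\,e^2). \tag{2.4}$$
The first says that $de^1=d\log p\wedge e^1$ and $de^2=d\log\mu\wedge e^2$. Hence there is a local diffeomorphism $\Xi=(x,y)$ with
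$$dx=e^1/p,\qquad dy=e^2/\mu=\lambda*dx .$$
When $b\equiv0$, we take $\Xi$ constant and $\tau=\infty$.

**Proposition 2.1.** *Given a solution, put*
$$g_B=\frac{N}{36V^2}|dz|^2,\qquad E^0=\frac{dx}6,\qquad E^1=-\frac{*dQ}{6p},\qquad E^2=\frac{dP}{6p}.$$
*Then*
$$\varphi=\lambda\operatorname{vol}_B\wedge\eta-\sum_{\alpha=0}^2E^\alpha\wedge\omega_\alpha-p\,\eta\wedge\omega_3$$
*is a torsion-free $G_2$-structure. Its metric is*
$$g=g_B+\lambda^2\eta^2+\frac\mu6\Big[(w_0+w_1)|e|^2+2w_2\langle e,e'\rangle+(w_0-w_1)|e'|^2\Big]. \tag{2.5}$$
*Here $(w_0,w_1,w_2)=(\cosh\tau,\cos\theta,\sin\theta)/\sinh\tau$, and $e,e'$ are suitably matched orthonormal coframes of the two unit spheres under $N_{1,1}\to S^2\times S^2$. The orbits have volume proportional to $V$.*

*Proof.* By (2.3), $-(E^0)^2+(E^1)^2+(E^2)^2=\mu^2g_B$ and $E^1\wedge E^2>0$. Take an oriented $g_B$-orthonormal coframe $f^1,f^2$, and let $f^3=\lambda\eta$. Then $\varphi=f^{123}-\sum f^i\wedge\sigma_i$, where $(\sigma_i)$ is the image of $\mu(\omega_1,\omega_2,\omega_3)$ under an element of $\mathrm{SO}_0(1,3)$. This is the standard form of a $G_2$-structure.

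The invariant anti-self-dual form on $\ker\eta$ is $\mu\sum w_\alpha\omega_\alpha$. It is the Hermitian form of the metric for the isotropy complex structure, which gives (2.5). Moreover,
$$*\varphi=\tfrac12\mu^2\omega_1^2-\sum_{\alpha=0}^2\lambda*E^\alpha\wedge\eta\wedge\omega_\alpha-\mu\operatorname{vol}_B\wedge\omega_3 .$$
The structure equations reduce $d\varphi=0=d*\varphi$ to
$$dE^0=0,\qquad d(\lambda*E^0)=0,\qquad 3E^2=dp,\qquad 4\lambda*E^1=d\mu^2,$$
$$dE^1=-2\lambda\operatorname{vol}_B,\qquad d(\lambda*E^2)=3\mu\operatorname{vol}_B .$$
The first line holds by definition, and the second is (2.2). ∎

Multiplying $(P,Q)$ by $t^6$ multiplies lengths and $W$ by $t$, and $(x,y)$ by $(t^3,t^4)$.

**Example 2.2.** The solution $P=Q=Y^6$ is $\mathbb R\times(\text{conifold})$.

**Example 2.3.** Write $z=(u+iv)^2$ with $u,v>0$. Then $\lambda=3u/2$, $\kappa=2v$ is a solution, with $w_1w_2=\pm\frac12$. It gives the flat metric $du^2+u^2g_{S^3}+dv^2+v^2g_{S^2}$ on $\mathbb R^4\oplus\mathbb R^3$.

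### 2.2 Interior estimates

Put $U=\log p$ and $T=\log\mu$. Then (2.2) reads
$$\Delta U=\nabla U\cdot\nabla T-2|\nabla U|^2+A^2N,\qquad \Delta T=\nabla U\cdot\nabla T-3|\nabla T|^2+B^2N. \tag{2.6}$$
The quantities
$$R_U=|\nabla U|^2-A^2N=A^2|F|^2\sin^2\theta,\qquad R_T=|\nabla T|^2-B^2N=B^2|F|^2\cos^2\theta$$
are non-negative, so
$$\Delta\log V\le-|\nabla\log\lambda|^2-|\nabla T|^2\le-\tfrac15|\nabla\log V|^2. \tag{2.7}$$
Thus $W$ is superharmonic, while $P$ and $Q$ are subharmonic. These facts, (2.7) and the next lemma remain true if the right-hand sides of (2.1) are multiplied by a common function with values in $[0,1]$.

**Lemma 2.4.** *There is an absolute constant $C$ such that $|\nabla\log P|+|\nabla\log Q|\le C/r$ at the centre of any disc of radius $r$ in the domain.*

*Proof.* Otherwise, choose points of almost maximal gradient and rescale. Since $|\Delta U|+|\Delta T|\le C(|\nabla U|^2+|\nabla T|^2)$, after subtracting constants we obtain a non-constant $C^1_{loc}$ limit $(U,T)$ on $\mathbb C$ satisfying (2.7). Its $W$ is positive and superharmonic on $\mathbb C$, hence constant. Then (2.7) makes $U$ and $T$ constant, a contradiction. ∎

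Equations (2.6) also give
$$\begin{aligned}\Delta\log\lambda+2\nabla(U+T)\cdot\nabla\log\lambda&=A^2N+R_T,\\ \Delta\log\kappa+\nabla(U+3T)\cdot\nabla\log\kappa&=2B^2N+R_U.\end{aligned} \tag{2.8}$$
Since $U+T=2U-\log\lambda$ and $U+3T=5T-\log\kappa$, it follows that
$$\operatorname{div}(P^2\nabla\log\lambda)\ge0,\qquad \operatorname{div}(Q^{5/3}\nabla\log\kappa)\ge0. \tag{2.9}$$
By (2.3) and $(\cosh\tau-t\sinh\tau)^2\ge1-t^2$, we have $R_T\le\frac32|\nabla\log\lambda|^2$ where $P/Q$ is large, and $R_U\le\frac32|\nabla\log\kappa|^2$ where $Q/P$ is large. In these two regions respectively, (2.8) gives
$$\operatorname{div}(Q^{4/3}\nabla\log\lambda)\le Q^{4/3}A^2N,\qquad \operatorname{div}(P^{5/4}\nabla\log\kappa)\le2P^{5/4}B^2N. \tag{2.10}$$

## 3. Approximate solutions

Fix $k\in\{3,4\}$, positive numbers $l_1,\dots,l_{k-1}$ and a small $\varepsilon>0$. Let $\mathcal R=[-1,1]\times[0,1]$.

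**Proposition 3.1.** *There are real points $z_1<\dots<z_k=-z_1$, with gaps at most $\frac14$, and a solution on $\mathcal R$ that extends evenly across the vertical sides, with the following properties.*

1. *$P=Q=\varepsilon$ on the bottom, and $D>0$ up to the boundary. The gradient of $b$ vanishes only at the $z_j$. Along the bottom, $b_Y$ changes sign at each $z_j$ and is positive to the right of $z_k$.*
2. *$P,Q\ge\varepsilon$, $a\le2\varepsilon+Y$ and $W\ge cY$. For $Y\ge\frac34$ we have $|\nabla b|\ge c|\nabla a|$. Here $c>0$ is an absolute constant.*
3. *The segment $\Xi([z_j,z_{j+1}])$ has length at most $l_j$, with equality if $z_{j+1}-z_j<\frac14$.*

*Proof.* **A fixed point.** Given gaps $h\in[0,\frac14]^{k-1}$, let
$$\Pi(z)=\prod_j\Big(\sin\frac{\pi z}2-\sin\frac{\pi z_j}2\Big).$$
This function is real on the bottom and sides. Along the top, its argument decreases strictly, by $k\pi$ in total. We look for $2ia_z=e^f$ and $2ib_z=\Pi e^g$, with $f,g$ real on $\partial\mathcal R$.

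Given $h$ and continuous $f,g$, put $a=2\varepsilon+\int_0^Y\operatorname{Re}e^f$ and $b=\int_0^Y\operatorname{Re}(\Pi e^g)$. Compute $A,B$ from $\max(P,\varepsilon)$ and $\max(Q,\varepsilon)$. Let $D_K$ be $|e^f|-|\Pi e^g|$ truncated to $[0,K]$. Solve
$$\bar\partial\tilde f=\frac i4(B+A)D_K\frac{|e^f|}{e^f},\qquad \bar\partial\tilde g=\frac i4(B-A)D_K\frac{|\Pi e^g|}{\Pi e^g},$$
with $\tilde f,\tilde g$ real on $\partial\mathcal R$. Reflection to a torus shows that solutions exist and are unique up to real constants. Fix the constants by
$$\int_0^1e^{\tilde f(-1+iY)}dY=1-2\varepsilon,\qquad \max_{Y=1}|\Pi e^{\tilde g-\tilde f}|=\tfrac1{100}.$$

Let $L_j$ be $\int_{z_j}^{z_{j+1}}|\Pi e^{f+g}|^{1/2}dX$, divided by $\varepsilon^{1/2}$ if $k-j$ is odd and by $\varepsilon^{1/3}$ otherwise. Let $\tilde h_j$ be $h_j+l_j-L_j$ truncated to $[0,\frac14]$.

The map $(f,g,h)\mapsto(\tilde f,\tilde g,\tilde h)$ is continuous, and its image is bounded in $W^{1,q}$ for every finite $q$. Schauder's theorem gives a fixed point. There $h_j>0$ and $L_j\le l_j$, with equality unless $h_j=\frac14$.

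At the fixed point, $\bar\partial e^f$ and $\bar\partial(\Pi e^g)$ are imaginary, so indeed $2ia_z=e^f$ and $2ib_z=\Pi e^g$. The truncated form of (2.1) holds, and $a=1$ on the top.

**Positivity.** The quotient $b_z/a_z$ is holomorphic where its modulus exceeds $1$. It reflects across the bottom and sides, so the maximum principle gives $|b_z/a_z|\le1$.

Near a point of equality, $\varsigma=\log(a_z/b_z)$ satisfies $\operatorname{Re}\varsigma\ge0$ and $|\bar\partial\varsigma|\le C\operatorname{Re}\varsigma$. By the similarity principle, $\varsigma$ is either locally constant or open at that point, and the latter is impossible. So the set of equality is open and closed. It misses the top, and hence $D>0$.

It follows that $P$ and $Q$ increase along the gradient lines of $a$. These all start on the bottom, so $P,Q\ge\varepsilon$. Subharmonicity gives $a\le2\varepsilon+Y$.

**Uniform bounds.** Integrating (2.7) against $Y^2$ gives $\int_{Y=1}\partial_Y\log V\le10$. On the top, $\partial_Y\log V\ge a_Y/3$, so $b$ has oscillation at most $\frac3{10}$ there. By the maximum principle, $b$ takes both signs on the top. Hence $P,Q\ge\frac13$ on the top, and $W\ge cY$ by superharmonicity.

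For $Y\ge\frac14$ we now have $P,Q\ge c$ and $|\Delta a|\le C|\nabla a|^2$. The standard gradient estimate for such scalar inequalities bounds $|\nabla a|$ on $Y\ge\frac12$. For $Y\le\frac12$, Lemma 2.4 shows that the positive function $a-2\varepsilon$ satisfies $|\Delta a|\le C|\nabla a|/Y$. So
$$|\nabla a|\le C(a-2\varepsilon)/Y\le C. \tag{3.1}$$
These bounds do not depend on $K$, and we choose $K$ so large that $D_K=D$.

Finally, on $Y\ge\frac12$ the function $g-f$ has bounded $\bar\partial$-derivative and reflects across the top. Its real part is bounded above, and is bounded below at one point of the top. Harnack's inequality gives the last claim in (2). ∎

We call these *approximate solutions*, and regard them as defined on the strip $0\le Y\le1$. The $z_j$ are the *corners*, and they cut the bottom of $\mathcal R$ into *edges*. On an $S^3$*-edge* we have $b_Y>0$, $\cos\theta=0$ and $x$ constant. On an $S^2$*-edge* we have $b_Y<0$, $\sin\theta=0$ and $y$ constant.

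At a corner, $F$ behaves like $(z-z_j)^{1/2}$ and $\theta$ increases by $\pi/2$. So $\Xi$ maps the bottom to a path with axis-parallel sides. The path turns right at each corner, and the image of $\mathcal R$ is on its left. A *normal* will mean the left unit normal of a side or, at a corner, any unit vector between the two adjacent ones.

**Lemma 3.2.** *There is a retraction $\Pr$ of $\mathcal R$ onto its bottom, $1$-Lipschitz for the flat metric $dx^2+dy^2$, such that*
$$\Xi(z)=\Xi(\Pr z)+t\,n .$$
*Here $n$ is a normal at $\Pr z$, and $t$ is at least the flat distance from the bottom to the horizontal line through $z$.*

*Suppose $O\in\mathbb R^2$ lies strictly to the right of the line through each side of the path. Then $\Xi-O$ has no zeros. It has a continuous argument taking values in the range of the normal angle enlarged by $\pi/2$ at each end, an interval of length $\pi+k\pi/2$.*

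*Proof.* The vertical sides of $\mathcal R$ map to straight segments, perpendicular to the top and bottom. Along the top, $\theta$ is strictly monotone. So the top consists of $k$ arcs, each with tangent in one quadrant. Attach to the outside of each arc the region between it and two sides of its bounding box.

The result is a flat polygonal disc whose only reflex angles are at the $z_j$. It is CAT(0). The bottom is a local geodesic in it, hence convex, and nearest-point projection onto the bottom is $1$-Lipschitz [BH99, II.2, II.5]. A shortest path to the bottom cannot bend before it arrives, so it is a normal segment.

Finally, $\langle\Xi(z)-O,n\rangle>0$ along the bottom and along each normal segment. This gives the second claim. ∎

**Lemma 3.3.** *In an approximate solution, consider a $g_B$-ball with interior centre that does not reach the top. In geodesic polar coordinates, the density of $V\operatorname{vol}_B$ divided by the sixth power of the radius is non-increasing.*

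*Proof.* Interior geodesics lift to geodesics normal to the orbits of a Ricci-flat $7$-manifold, so the usual Riccati comparison applies along them. We need only show that minimising paths between interior points avoid the bottom.

Write $g_B=e^{2\sigma}|dz|^2$, where $e^\sigma=D/12V$. On an edge, (2.1) gives
$$D_Y=\Delta a-\operatorname{sgn}(b_Y)\Delta b=D\,\partial_Y\log V .$$
So $\sigma_Y=0$, and the edges are geodesics. A minimising path touching an edge must follow it.

Near a corner, $f\in W^{2,q}$ and $g$ is bounded. Schauder estimates on half-annuli then give $|\nabla\sigma|\le C$ and $|\nabla^2\sigma|\le C/|z-z_j|$. Hence $|\sigma_Y|\le CY/|z-z_j|$. A minimising path through $z_j$ must be tangent to the bottom there. Written as a graph, it satisfies
$$|Y''|\le C\big(Y/|X-z_j|+|Y'|\big),$$
so $Y\equiv0$ by Gronwall's inequality. Thus a minimising path that touches the bottom never leaves it. ∎

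## 4. Smooth extensions over the singular orbits

### 4.1 Compactness

We use Domar's theorem [Dom57]: a non-negative subharmonic function on a disc, bounded by $C|Y|^{-C}$, is bounded on each smaller disc in terms of $C$.

Consider a rescaled approximate solution on a large half-disc. Apply the theorem to $P$ minus its boundary value, extended by zero. With Lemma 2.4 and a harmonic barrier, this gives
$$0\le P-P|_{Y=0}\le C\,P(i)\,Y\quad\text{on } D_4^+, \tag{4.1}$$
and likewise for $Q$.

**Lemma 4.1.** *On $D_4^+$, let $\Psi>0$ be subharmonic and suppose $Y|\nabla\log\Psi|+Y|\nabla u|\le C_0$. Assume that $\operatorname{div}(\Psi^\gamma\nabla u)\ge0$ for some $\gamma\in[\frac54,2]$, and that $\Psi^2u_+^{20}\to0$ at the real axis. If $h$ is small and $u\le0$ on $D_2^+\cap\{Y\ge h\}$, then $u\le Ce^{-c/\sqrt h}$ on $D_1^+$. The constants depend only on $C_0$.*

*Proof.* Normalise $\Psi(i)=1$. For $t\ge0$, put $G_t=\Psi^2(u-t)_+^{20}$. Where $u>t$, set $\alpha=\nabla\log\Psi$ and $\beta=\nabla u/(u-t)$. Then
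$$\Delta G_t\ge G_t\big(2|\alpha|^2+20(4-\gamma)\alpha\cdot\beta+380|\beta|^2\big)\ge0,$$
because $55^2<8\cdot380$. By Domar's theorem, $G_t\le C$ on $D_2^+$.

Suppose $u\le t$ on $D_r^+\cap\{Y\ge h\}$. Then $G_t$ is supported in a layer of height $h$. Comparison with $\cosh((X-X_0)/h)\cos(Y/h)$ gives $G_t\le Ce^{-1/\sqrt h}$ on $D^+_{r-2\sqrt h}$. Since $\Psi\ge cY^{C}$, we get $u\le t+e^{-c/\sqrt h}$ on the part of that half-disc where $Y\ge h/2$.

Iterate with $h,h/2,h/4,\dots$. The losses in radius and in level are both summable. ∎

Suppose now that $P(i)$ and $Q(i)$ are bounded above and below. By (2.9) and Lemma 4.1, $\lambda$ and $\kappa$ are locally bounded above, up to the real axis. By (3.1), (4.1) and Lemma 2.4,
$$\sqrt N\le C\min(1,P/Y,Q/Y),\qquad |F|\le|\nabla a|\le C\min(1,a/Y).$$
As $a^{2/3}/p=(\lambda+\kappa)^{2/3}\kappa^{1/3}$, it follows that
$$\sqrt N/V\le CY^{-5/6},\qquad |\nabla\Xi|\le CY^{-2/3}. \tag{4.2}$$
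So $P$, $Q$, $\Xi$ and the distance functions of $g_B$ are equicontinuous up to the real axis.

A *limit solution* is a limit, positive for $Y>0$, of approximate solutions with $\varepsilon\to0$. It is either an unscaled limit on the strip, or a limit on $\mathbb H$ of $t_n(P_n,Q_n)(X_n+r_nz)$ with $r_n\to0$ and $t_n\varepsilon_n\to0$.

A limit solution vanishes on the real axis, and it is a solution in our sense. Indeed, by the similarity principle and Hurwitz's theorem, $a_z$ has no zeros, and $b_z$ either has none or vanishes identically. If $D$ had a zero, it would vanish identically, as in Proposition 3.1. Then $P,Q$ would be harmonic with orthogonal gradients, contradicting Hopf's lemma.

By a diagonal argument, limits of rescalings of limit solutions are again limit solutions. Subsequential limits exist whenever $P/Q$ stays bounded above and below at the base point. On the strip, $b\not\equiv0$ by Proposition 3.1(2). On $\mathbb H$, if $b\equiv0$ then $W$ is harmonic, and we have a multiple of Example 2.2.

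### 4.2 Regular points

It remains to understand what happens when $P/Q$ degenerates. Set
$$u=\big(\log\lambda,\ \log(V/Y^2)\big)\ \text{ if $P/Q$ is large},\qquad u=\big(\log\kappa,\ \log(V/Y^3)\big)\ \text{ if $Q/P$ is large}.$$

**Lemma 4.2.** *Consider rescaled limit solutions on domains exhausting $\mathbb H$, with $(P/Q)(i)\to\infty$ or $0$. Then $\nabla u\to0$ locally uniformly in $\mathbb H$.*

*Proof.* Suppose $P/Q\to\infty$. Then $A^2N\le(A/B)^2|\nabla T|^2\to0$. Normalise $P$ and $Q$ separately at $i$ and take a $C^1_{loc}$ limit. By (2.9), (2.10) and (4.1), Lemma 4.1 applies at every scale to $\pm\ell$ minus any constant, where $\ell$ is the limit of $\log\lambda$. So $\ell$ is bounded on $\mathbb H$.

Let $S=\sup\ell$. Since $|\Delta\ell|\le C|\nabla\ell|/Y$, Harnack's inequality and Lemma 4.1 give
$$\sup_{D_R^+}\ell\le S-ch^C\big(S-\ell(iR)\big)+Ce^{-c/\sqrt h}.$$
Letting $R\to\infty$ and then $h\to0$ shows that $\ell(iR)\to S$. In the same way $\ell(iR)\to\inf\ell$, so $\ell$ is constant. By (2.6), $p$ is then harmonic, hence a multiple of $Y$.

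If $P/Q\to0$, the same argument makes $\kappa$ constant and $\mu$ a multiple of $Y$. ∎

**Proposition 4.3.** *There is a constant $L$ with the following property. Suppose a limit solution is defined on the half-disc of radius $LY_0$ about $X_0\in\mathbb R$, and $P/Q\ge L$ (resp. $Q/P\ge L$) at $X_0+iY_0$. Then*
$$Y^j|\nabla^ju|\le C_j(Y/Y_0)^{9/10}\qquad(j\ge1,\ \ |X-X_0|\le Y_0,\ \ Y\le Y_0).$$
*The $G_2$-structure extends smoothly over this interval of the real axis, with orbits $S^3$ (resp. $S^2$). Convergence of limit solutions is smooth across these orbits.*

*Proof.* Take $Y_0=1$ and $P/Q\ge L$, and fix a small $\delta>0$. By Lemma 4.2, $Y|\nabla u|\le\delta$ wherever $P/Q$ is large enough. Since $P/Q=Y^{-1}e^{(5u_1-u_2)/2}$, this condition persists as $Y$ decreases. For large $L$ it therefore holds on a wider box, where also $Q/P\le Y^{1/2}$.

Write $\mathcal L_n=\Delta+nY^{-1}\partial_Y$. By (2.6),
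$$\begin{aligned}\mathcal L_4u_1&=-2\nabla u_1\cdot\nabla u_2+A^2N+R_T,\\ \mathcal L_2u_2&=-\tfrac12|\nabla u_2|^2-\tfrac32|\nabla u_1|^2+A^2N-R_T.\end{aligned}$$
The right-hand sides are bounded by $C|\nabla u|^2+C/Y$. When $Q/P\ge L$, the same bound holds for $\mathcal L_5u_1$ and $\mathcal L_2u_2$.

A solution of $\mathcal L_nv=0$ with $Y|\nabla v|\le1$ lifts to a harmonic function in $n+2$ dimensions, with at most logarithmic growth along a line. It is therefore smooth across that line. For each small $\vartheta$, and for $\delta$ small enough, compactness now gives
$$(Y|\nabla u|)(X+iY)\le C\vartheta\sup_{X+D^+_{Y/\vartheta}}\big(Y|\nabla u|\big)+C_\vartheta Y,$$
with $C$ independent of $\vartheta$. Fixing a small $\vartheta$ and iterating gives the estimate for $j=1$. Interior Schauder estimates give the rest.

In the first case, $|w_1|=\sqrt{R_T}/(B\sqrt N)=O(Y^{9/10})$. Up to relative errors of the same order, $B\sqrt N=1/Y$ and $w_0=|w_2|=2\lambda/3\kappa$. So, up to such errors, (2.5) equals
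$$\Big(\frac\kappa{2Y}\Big)^2\Big(dX^2+dY^2+\tfrac14Y^2|e\mp e'|^2\Big)+\Big(\frac{2\lambda}3\Big)^2\Big(\tfrac94\eta^2+\tfrac14|e\pm e'|^2\Big).$$
In the second case, $w_2=O(Y^{9/10})$, $A\sqrt N\sim2/Y$ and $w_0\sim|w_1|\sim3\kappa/4\lambda$. Up to exchanging $e$ and $e'$, the metric is approximately
$$\Big(\frac{2\lambda}{3Y}\Big)^2\Big(dX^2+dY^2+Y^2\big(\tfrac94\eta^2+\tfrac14|e'|^2\big)\Big)+\Big(\frac\kappa2\Big)^2|e|^2.$$

With $u$ frozen, these are smooth connection metrics on $\mathbb R\times TS^3$ and on $\mathbb R\times\mathcal O(-1)^{\oplus2}$. The errors have derivative $O(Y^{-1/10})$, so $g$ extends as a $W^{1,20}$ metric. It is Ricci-flat off a submanifold of codimension at least three, hence weakly Ricci-flat. It is therefore smooth in harmonic coordinates, with uniform estimates. The parallel form $\varphi$ extends with it. ∎

Call $X_0\in\mathbb R$ *regular* if $P/Q\to\infty$ or $0$ along the vertical line at $X_0$. Regularity is an open condition, both in $X_0$ and in the limit solution. Above a non-regular point, $P/Q$ stays in $[1/L,L]$ at all scales allowed by the proposition.

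At a regular point, $\Xi$ moves along the boundary with speed $|y_X|=2\lambda^3\kappa/Y>0$ or $|x_X|=3\lambda\kappa^2/Y>0$, according to the type. This has two consequences. Corners are never regular, provided the edges meeting there are of different types. Also, the singular orbits over a regular interval have the type of the edge containing it, and they sweep out the volume
$$\tfrac{4\pi^2}{27}\int|dy|\quad(S^3\text{-edge}),\qquad \tfrac{2\pi}9\int|dx|\quad(S^2\text{-edge}). \tag{4.3}$$

## 5. Conical solutions

**Proposition 5.1.** *Let $0$ be a non-regular point of a limit solution. Every blow-up at $0$ is homogeneous: $(P,Q)(tz)=t^n(P,Q)(z)$ for some $n>0$. If the domain is $\mathbb H$, so is every blow-down.*

*Proof.* In the approximating sequence, take balls whose centres tend to $0$. By Lemma 3.3, their volume ratios $s^{-7}\int_{B(s)}V\operatorname{vol}_B$ subconverge to a non-increasing function $\Theta(s)$.

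By (4.2), the point $ir$ is within distance $CW(ir)$ of the centre. By compactness, it is itself the centre of a ball of radius $cW(ir)$ and weighted volume at most $CW(ir)^7$. Volume comparison about $ir$ then bounds $\Theta$. So $\Theta$ has a finite limit at $0$ and, on $\mathbb H$, at $\infty$. Also $W(ir)\to0$ as $r\to0$, and $W(ir)\to\infty$ as $r\to\infty$ by (4.1).

Along a diagonal sequence giving the blow-up or blow-down, the volume ratio therefore tends to a constant. The distance functions converge to a function $d$, continuous on $\overline{\mathbb H}$, with $d(0)=0$ and $|\nabla d|_{g_B}=1$. Integration by parts in polar coordinates shows that $d^{-5}$ is weakly harmonic on the $7$-manifold.

Bochner's formula now gives $\operatorname{Hess}d^2=2g$. Hence $d\nabla d$ scales $\varphi$ with weight $3$, and $P,Q$ with weight $6$. Moreover, $\log d$ is harmonic on $\mathbb H$. If $t$ is its conjugate, then $(P,Q)=d^6(P_0(t),Q_0(t))$.

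Write $W=d\,W_0(t)$. Superharmonicity gives $W_0''+W_0\le0$, so $t$ ranges over a bounded interval, say $(0,t_0)$. As $z$ approaches the real axis, $W\to0$, so $d\to0$ or $t\to\{0,t_0\}$. The imaginary part of $(de^{it})^{\pi/t_0}$ is thus a positive harmonic function vanishing on $\mathbb R$. So $(de^{it})^{\pi/t_0}=cz$. ∎

**Lemma 5.2.** *If $b\not\equiv0$, the regular points of a limit solution are dense. In particular, $\Xi$ is not constant on any real interval.*

*Proof.* We first show that $\tau(X+iY)$ cannot tend to $\infty$ as $Y\to0$ for every $X$ in an interval. Suppose it does. By Baire's theorem, $\tau$ is as large as we like on some box $I\times(0,Y_0]$. By compactness and Lemma 4.2, the solution is then close to Example 2.2 near each point of the box, at the scale $Y$. So $\nabla a$ is almost vertical and $A/B$ is close to $\frac32$. This gives $Z(\partial_Y)\ge0$.

Let $\psi>0$ be the first Dirichlet eigenfunction of $I$, and put $J(Y)=\int_I\psi\tau\,dX$. By (2.4), $d\tau-Z$ is coclosed. Using $\tau\ge0$ and $|Z|\le C/Y$, we find
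$$\Big(J'-\int_I\psi\,Z(\partial_Y)\,dX\Big)'\le CJ+C/Y .$$
Hence $-J'\le C+C|\log Y|+C\int_Y^{Y_0}J$. So $J$ is bounded, contradicting Fatou's lemma.

Next, take a homogeneous solution with a non-regular point $X_0\ne0$. Its blow-ups at $X_0$ are homogeneous and translation invariant, so they have the form $(c_1Y^n,c_2Y^n)$. Substitution in (2.2) forces $c_1=c_2$. Thus $\tau\to\infty$ above the whole ray through $X_0$, and so $b\equiv0$.

Finally, suppose an interval has no regular points. Then neither do the blow-ups at its points, so these have $b\equiv0$. Hence $\tau\to\infty$ above the interval, a contradiction. ∎

A homogeneous limit solution with $b\not\equiv0$ is therefore regular on $\mathbb R\setminus\{0\}$. It is the cone over a smooth closed nearly Kähler manifold of cohomogeneity one. Write $\phi=\arg z$, and define the *rotation number* $j\in\mathbb Z$ by $\theta|_{\phi=0}-\theta|_{\phi=\pi}=j\pi/2$.

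**Lemma 5.3.** *We have $j\ge1$, and $w_1w_2$ has exactly $j-1$ zeros in $0<\phi<\pi$. The argument of $\Xi-\Xi(0)$ increases by $\pi+j\pi/2$ along the semicircle.*

*Proof.* Evaluating (2.4) on the radial field, and using (2.3), gives
$$-\partial_\phi\theta=\tfrac n6\sinh\tau\,\big[5\cosh\tau-(3Q/P+2P/Q)\sinh\tau\big].$$
Where $\cos\theta=0$, we have $\tanh\tau=Q/P$, and the bracket is $3/\cosh\tau$. Where $\sin\theta=0$, it is $2/\cosh\tau$. It tends to $2$ at an $S^3$ orbit and to $1$ at an $S^2$ orbit. So $\theta$ is strictly decreasing near both ends and whenever it meets $\frac\pi2\mathbb Z$. This proves the first two claims.

With $\Xi(0)=0$, homogeneity gives $zF=\frac n6(3px+4i\mu y)$. Also $\arg(zF)=\arg(za_z)+\frac\pi2-\theta$. The function $za_z$ has positive real part, and its argument runs from $-\pi/2$ to $\pi/2$. The last claim follows. ∎

**Proposition 5.4.** *If $j=1$, the cone is flat $\mathbb R^7$.*

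*Proof.* We use the equations of Appendix A, starting from the $S^2$ orbit. Then $m=w_1w_2>0$. Put
$$s_1=\lambda^2/w_2^2,\qquad s_2=\kappa^2/w_1^2,\qquad s_3=\lambda x_1/m,$$
$$q_1=4s_1+9s_2-36,\qquad q_2=5s_3-2s_1+3s_2+3.$$
The time $\int m\,dt/\mu$ runs over all of $\mathbb R$. In this time, (A.1) gives $\dot m=-q_2m$ and
$$\dot s_1=2s_1(3-s_3-3s_2+q_2),\qquad \dot s_2=2s_2(2s_1-2s_3-6+q_2),$$
$$\dot s_3=s_3(s_3+3+q_2)-s_1(2+s_2).$$
Therefore
$$5\dot q=\begin{pmatrix}12s_2-4s_1&32s_1+54s_2\\1+3s_1+5s_2&6q_2-6-2s_1-3s_2\end{pmatrix}q .$$
By (A.2), $(s_1,s_2,s_3)$ goes from $(9,0,3)$ to $(0,4,-3)$. So $q\to0$ at both ends, and the matrix tends to
$$\begin{pmatrix}-36&288\\28&-24\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}48&216\\21&-18\end{pmatrix}.$$
Both limits have negative determinant, and the off-diagonal entries are positive at all times.

Suppose $q\not\equiv0$. If $q_1q_2\ge0$ at some time, this persists. The direction of $q$ then tends to the expanding eigenvector at $+\infty$, so $q\not\to0$. If instead $q_1q_2<0$ at all times, the same argument in reversed time shows that $q\not\to0$ at $-\infty$. Hence $q\equiv0$.

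The algebraic relations in (A.1) now give $\lambda^2=\frac94\kappa^2w_2^2$ and $\kappa^2=\frac{16}9\lambda^2w_1^2$. So $m=\frac12$. This fixes the parameter $\mathfrak a$ in (A.2) at its value for Example 2.3. ∎

## 6. Complete solutions

Let $\mathcal S$ be a closed sector of angle $3\pi$ in the universal cover of $\mathbb R^2\setminus\{0\}$, bounded by two rays on which $x=0$. Put $\|(x,y)\|=|x|^{1/3}+|y|^{1/4}$.

**Lemma 6.1.** *Consider a limit solution with $b\not\equiv0$, and a compact half-disc or rectangle $\mathcal U$ in its domain, based on the real axis. Suppose that $\pm(\Xi-O)$ lifts to a map $\mathcal U\to\mathcal S$, and that $|\Xi-O|\ge c_1>0$ on $\partial\mathcal U\cap\mathbb H$. Then*
$$W\le C\,\|\Xi-O\|\quad\text{on }\mathcal U. \tag{6.1}$$
*For fixed $c_1$, the constant is independent of $O$. It is also uniform along any sequence of such solutions converging to one with $b\not\equiv0$.*

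*Proof.* **The barrier.** If $dy=\lambda*dx$, then every function $\Phi(x,y)$ satisfies
$$\Delta\Phi=|\nabla x|^2(\Phi_{xx}+\lambda^2\Phi_{yy})-\nabla\log\lambda\cdot(\Phi_x\nabla x-\Phi_y\nabla y). \tag{6.2}$$
At a point where $\lambda$ and $\Phi$ agree to first order, the right-hand side equals $|\nabla x|^2\Phi\,\mathcal T\Phi$, where
$$\mathcal T\Phi=(\log\Phi)_{xx}+\tfrac12(\Phi^2)_{yy}.$$

Consider the Legendre function of the second kind
$$\mathsf L(t)=\tfrac12(5t^3-3t)\operatorname{artanh}t-\tfrac52t^2+\tfrac23 .$$
It is positive at $0$ and near $\pm1$, and negative at $\pm\sqrt{3/5}$. So it has at least four zeros in $(-1,1)$.

The function $x^*=|z|^3\mathsf L(\cos\phi)$ solves $\operatorname{div}(Y\nabla x^*)=0$ and has no critical points in $\mathbb H$. Let $y^*$ be homogeneous of degree $4$, with $dy^*=Y*dx^*$. The argument of $(x^*,y^*)$ is strictly monotone in $\phi$, and changes by $\pi$ between consecutive zeros of $x^*$. So, up to sign, $(x^*,y^*)$ maps the sector spanned by four consecutive zeros diffeomorphically onto $\mathcal S$.

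Regarded as a function on $\mathcal S$, the coordinate $Y$ is a positive solution of $\mathcal T\Phi=0$ with $\Phi(t^3x,t^4y)=t\Phi(x,y)$. For functions of this homogeneity, $\mathcal T$ reduces to a regular second-order ordinary differential operator on a compact interval. Solving with a small negative right-hand side gives a positive homogeneous $\Phi$ on $\mathcal S$ with $\mathcal T\Phi<0$.

**Comparison.** We may assume that the sign in the statement is $+$. For large $t$, we have $W<\Phi(t(\Xi-O))$ on $\mathcal U$. Decrease $t$ until equality first occurs. It suffices to bound this value of $t$.

Suppose it tends to infinity along a sequence. The contact points are then interior, and at each of them
$$|\nabla W|\ge t\,|\nabla\Phi|\min(|\nabla x|,|\nabla y|).$$
In particular, they approach the real axis. Rescale so that the contact point is $i$ and $W(i)=1$. As $|\nabla\Phi|\ge c$ on $\{\Phi=1\}$, the minimum above tends to zero.

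If $P/Q$ tended to $\infty$ or $0$ at $i$, Lemma 4.2 would make this minimum asymptotic to $2\lambda^{1/2}$ or $3/\lambda$ respectively. In both cases it would tend to infinity. So the rescalings converge to a limit solution with $F(i)=0$. This is Example 2.2, in which $\lambda=W=Y$.

Apply (6.2) to $t(\Xi-O)$. At $i$, the functions $\lambda$, $W$ and $\Phi$ agree to first order in the limit, and $t|\nabla x|$ is bounded above and below. Hence $\Delta\Phi\le-c<0$, while $\Delta W\to0$. This is impossible at a maximum of $W-\Phi$. ∎

Inequality (6.1) is scale invariant. It fails for Example 2.2, where $\Xi$ is constant and $W$ is unbounded.

**Proposition 6.2.** *Consider a limit solution on $\mathbb H$ with $b\not\equiv0$, in which the $k$ corners converge to distinct points. Then every other real point is regular. Adding one fixed point over each corner gives a smooth $G_2$-manifold.*

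*Proof.* Let $X_0$ be non-regular, and put $o=\Xi(X_0)$. By Lemma 5.2, the boundary path has positive length on each side of $o$. By Lemma 3.2 and (4.2), a small half-disc $\mathcal U$ about $X_0$ is mapped into a closed sector with vertex $o$. Its angle is $3\pi/2$ if $X_0$ is a corner, and $\pi$ otherwise.

Since $\Xi$ is open in $\mathbb H$, it omits $o$ on the closed semicircle bounding $\mathcal U$. Apply Lemma 6.1, letting $O$ tend to $o$ from outside the sector. This gives $W\le C\|\Xi-o\|$. So every blow-up at $X_0$ has $b\not\equiv0$.

By Lemma 5.3, the image of a blow-up has angle $\pi+j\pi/2$ with $j\ge1$. Hence $X_0$ is a corner and $j=1$. By Proposition 5.4, all blow-ups are flat $\mathbb R^7$, and the convergence is smooth away from the origin.

A fixed combination of the squared norms of the Killing fields equals the squared radius in the flat model. Use the same combination to define $r$ near our point. Then $\operatorname{Hess}r^2\to2g$, $|\nabla r|\to1$ and $|\mathrm{Rm}|=o(r^{-2})$.

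We have $\Delta|\mathrm{Rm}|\ge-C|\mathrm{Rm}|^2$, and both $r^{-1}$ and $r^{-3}$ are supersolutions of $\Delta+C|\mathrm{Rm}|$ near the point. The maximum principle gives $|\mathrm{Rm}|\le C/r+\delta r^{-3}$ for every $\delta>0$. So we have a Ricci-flat punctured ball, with annuli close to Euclidean ones and curvature in $L^{7/2}$. The singularity is removable by [BKN89, §5]. ∎

**Theorem 6.3.** *For $k=3,4$ and any assigned volumes, there is a complete manifold $M_k$ with holonomy $G_2$ satisfying (1) and (2) of the first theorem of the Introduction. Its tangent cones at infinity have smooth links as in (3).*

*Proof.* Choose $l_j$ so that (4.3) gives the assigned volumes. Multiply $l_j$ by $\delta^3$ on the $S^2$-edges and by $\delta^4$ on the $S^3$-edges. Letting $\varepsilon\to0$ in Proposition 3.1 gives a limit solution $(P_\delta,Q_\delta)$ on the strip.

As $\delta\to0$, a subsequence converges to a limit solution $(P_0,Q_0)$ with $b\not\equiv0$, in which $\Xi$ is constant on $[z_1,z_k]$. By Lemma 5.2, $r_\delta=z_k-z_1\to0$. For small $\delta$, the edges between corners therefore have exactly the prescribed lengths. The corners are then distinct and non-regular, so Proposition 4.3 gives
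$$1/L\le(P_\delta/Q_\delta)(iR)\le L\qquad\text{for } r_\delta\le R\le1/L. \tag{6.3}$$

As $k\le4$, the points strictly to the right of all sides of the boundary path form a non-empty open rectangle. It lies in the bounding box of the points $\Xi(z_j)$. Choose $O_\delta$ in it. The last edge is an $S^3$-edge and $\pi+k\pi/2\le3\pi$, so by Lemma 3.2 the map $\pm(\Xi-O_\delta)$ lifts to $\mathcal S$.

Take $\mathcal U=[-1,1]\times[0,\frac12]$. On its top, $|\Xi-O_\delta|\ge c$ by Lemma 3.2. On each vertical side, the coordinate that varies along the adjacent edge is constant. The two outer edges of $(P_0,Q_0)$ have positive length, so $|\Xi-O_\delta|\ge c$ there too. Thus (6.1) holds uniformly in $\delta$.

Now rescale $z$ by $r_\delta$. By (6.3), we obtain a limit solution on $\mathbb H$. It satisfies (6.1), so $b\not\equiv0$. Its bounded edges have finite lengths by (4.2), and at least one length is positive by Lemma 5.2. After one further scaling, they are therefore exactly the $l_j$. In particular, the corners are distinct, and Proposition 6.2 gives a smooth $G_2$-manifold $M_k$.

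By (6.1), every blow-down has $b\not\equiv0$. It is thus a cone with smooth link, and the convergence is smooth away from the vertex. The region $R<|z|<2R$ has width at least $cW(iR)$, which tends to infinity. So $M_k$ is complete.

Since $\theta$ jumps by $\pi/2$ at each corner, the link has rotation number $k$. Its singular orbits are $S^2$ and $S^3$ for $k=3$, and two copies of $S^3$ for $k=4$. So it is $S^6$ or $S^3\times S^3$ [PS10, FH17].

A homogeneous nearly Kähler structure on either manifold is the standard one [But05], and its cohomogeneity one $G$-action is unique up to automorphisms. For these standard structures, $w_1w_2$ has no interior zero on $S^6$ (Example 2.3) and one on $S^3\times S^3$ [SF24, §2]. By Lemma 5.3, our links have two and three. They are therefore inhomogeneous.

Retracting $\overline{\mathbb H}$ first onto $\mathbb R$ and then onto $[z_1,z_k]$ retracts $M_k$ onto the chain of spheres lying over the bounded edges. At a fixed point, consecutive spheres are tangent to the two summands of $\mathbb R^3\oplus\mathbb R^4$. Each $3$-sphere is a component of the fixed set of an $\mathrm{SU}(2)$ factor, and so is associative. The restriction of $\varphi$ to the $4$-sphere is closed and $\mathrm{SO}(4)$-invariant, and so vanishes. The volumes are given by (4.3).

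Finally, $M_k$ is simply connected. If its holonomy were smaller than $G_2$, it would split off a line. So would its tangent cone, which has smooth link and would then be flat. ∎

## 7. The rate and the Hitchin index

By [CM14], a complete Ricci-flat manifold with Euclidean volume growth, one of whose tangent cones at infinity has smooth link, has a unique tangent cone up to isometry. The blow-downs of $M=M_k$ form a connected family, and the link has only countably many isometric $G$-actions up to conjugacy. So the parameter $\mathfrak b$ of (A.2) is the same for all blow-downs.

We may therefore identify the end of $M$ equivariantly with that of a single cone, over a link $\Sigma$, so that $\varphi-\varphi_C\to0$ in all scale-invariant norms. Obtaining a rate requires the following infinitesimal rigidity.

**Lemma 7.1.** *The space $\mathcal E(12)$ of $\Sigma$ has no non-zero $G$-invariant element.*

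*Proof.* Such an element gives a nowhere-zero solution $(\xi,\chi)$ of (A.3), regular at both ends. Let $\vartheta_-,\vartheta,\vartheta_+$ be continuous arguments of
$$\lambda w_1+i\mu w_2,\qquad \xi-i\chi,\qquad u_0+iv_0 .$$
By Lemma 5.3, the total increase of $\vartheta_+$ exceeds that of $\vartheta_-$ by $\pi$.

The function $h_1$ is a negative multiple of $\sin(\vartheta-\vartheta_-)$. At a zero of $h_1$, we have $(\xi,\chi)=\alpha(\lambda w_1,-\mu w_2)$ and $h_1'=-2\alpha\lambda^2w_1^2/\mu^2$. So $\vartheta-\vartheta_-$ can cross $\pi\mathbb Z$ only upwards.

Likewise, $J=v_0\xi+u_0\chi$ is a negative multiple of $\sin(\vartheta-\vartheta_+)$. At a zero of $J$, we have $(\xi,\chi)=\alpha(u_0,-v_0)$ and
$$\alpha J'=6\big(\lambda w_1^2\chi^2/\mu^2+2w_1w_2\xi\chi/\mu+2w_2^2\xi^2/\lambda\big)\ge0 .$$
So $\vartheta_+-\vartheta$ also crosses $\pi\mathbb Z$ only upwards. In both cases the crossing speed vanishes only at isolated times, so a multiple of $\pi$ cannot be reached from above in the interior.

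By (A.2) and (A.4), the three angles agree modulo $\pi$ at a singular orbit. If we normalise them to be equal there, then $\vartheta_-<\vartheta<\vartheta_+$ immediately afterwards. Reversing time, both differences approach $\pi\mathbb Z$ from below at the other end. Each therefore increases by at least $\pi$. Their sum increases by exactly $\pi$, a contradiction. ∎

Recall that $3$-forms of type $27$ correspond to trace-free symmetric tensors. Closed and coclosed ones correspond to tensors that are divergence-free and annihilated by the Lichnerowicz Laplacian. If $\Delta u$ is constant, put
$$\zeta(u)=\mathcal L_{\nabla u}\varphi-\tfrac37(\Delta u)\varphi .$$
This form corresponds to the trace-free Hessian of $u$. It is closed, and it is coclosed because
$$-*\zeta(u)=\mathcal L_{\nabla u}(*\varphi)-\tfrac47(\Delta u)*\varphi. \tag{7.1}$$

**Lemma 7.2.** *Let $\zeta$ be an invariant, closed and coclosed form of type $27$ on the cone, homogeneous of order $\nu\in(-3,0]$. Then*
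$$\zeta=\zeta(H)+d(r^{\nu+3}\beta),$$
*where $H$ is invariant, harmonic and homogeneous, and $\beta\in\mathcal E((\nu+3)(\nu+4))$ is invariant.*

*Proof.* Let $h$ be the corresponding tensor and $E=r\partial_r$. Since $\nabla E=\mathrm{Id}$, the $1$-form $h(E,\cdot)$ is harmonic and divergence-free, and $h(E,E)$ is harmonic of degree $\nu+2$.

If $\nu+2>1$, we can remove $h(E,E)$ by subtracting a Hessian. Otherwise, $h(E,E)$ is constant by the Lichnerowicz–Obata theorem. The constant vanishes, because the flux of $h(E,\cdot)$ through a level set of $r$ is independent of $r$.

Now $h(E,\cdot)$ restricts to a coclosed $1$-form on $\Sigma$ with eigenvalue $(\nu+2)(\nu+5)\le10$. It is therefore dual to an invariant Killing field. Such a field is a constant multiple of the Reeb field, which is not Killing since $w_2\not\equiv0$. So $h$ is tangential.

This means that $\zeta=r^{\nu+2}dr\wedge\beta+r^{\nu+3}\gamma$ with $\beta\in\Omega^2_8$. The equations $d\zeta=0=d^*\zeta$ read $d\beta=(\nu+3)\gamma$, $d^*\beta=0$ and $d^*\gamma=(\nu+4)\beta$. The claim follows after rescaling $\beta$. ∎

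**Theorem 7.3.** *The manifolds $M_k$ are asymptotically conical.*

*Proof.* On the cone, closed and coclosed $3$-forms have orthogonal expansions into homogeneous ones, with a discrete set of real orders. Choose $\delta\in(0,1)$ so that $0$ is the only possible order in $[-\delta,\delta]$, and $2$ is the only possible degree of a harmonic function in $[2-\delta,2+\delta]$.

By Lemmas 7.1 and 7.2, the invariant solutions of type $27$ and order $0$ are the forms $\zeta(H_C)$, with $H_C$ harmonic of degree $2$. By Sturm–Liouville theory, these invariant $H_C$ span a space of dimension at most one.

Weighted Fredholm theory [LM85] requires only that the coefficients converge at infinity. It gives an invariant $u=O(r^{2+\delta/2})$ on $M$ with $\Delta u=14$. If $H_C\neq0$ exists, the index jump also gives an invariant harmonic $H$ that is $O(r^{2+\delta/2})$ but not $O(r^{2-\delta})$. Otherwise, put $H=H_C=0$.

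Let $n_j$ be the scale-invariant $L^2$-norm of a closed and coclosed $3$-form on $\{2^j\le r\le2^{j+1}\}$. There is $j_0$ such that, for $j\ge j_0$ and $w=\pm\delta$,
$$n_{j+1}\ge2^wn_j\implies n_{j+2}\ge2^wn_{j+1}. \tag{7.2}$$
Indeed, a limit of counterexamples would give equality in the Cauchy–Schwarz inequality $n_1^2\le n_0n_2$ on the cone. It would then be homogeneous of order $w$.

For each $j$, choose $(\alpha_j,\beta_j)\in S^1$ so that $\zeta_j=\alpha_j\zeta(u)+\beta_j\zeta(H)$ is orthogonal to $\zeta(H_C)$ on the $j$-th annulus. If $H=0$, take $(1,0)$. By (7.2) and the growth bound, the norms of $\zeta_j$ satisfy $n_{i+1}\le2^\delta n_i$ for $i\ge j_0$.

We claim that $n_j(\zeta_j)<2^{-\delta}n_{j-1}(\zeta_j)$ for large $j$, unless $\zeta_j=0$. Otherwise, all later ratios lie in $[2^{-\delta},2^\delta]$. A normalised limit on the cone then has no positive orders, and has a non-zero component of order $0$. This contradicts the orthogonality.

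By (7.2), $n_{i+1}(\zeta_j)\le2^{-\delta}n_i(\zeta_j)$ for $j_0\le i<j$. In the limit, we obtain $\alpha\zeta(u)+\beta\zeta(H)=O(r^{-\delta})$ with $(\alpha,\beta)\in S^1$. The choice of $H$ forces $\alpha\ne0$.

After replacing $u$ by $u+\beta H/\alpha$, we have $\operatorname{Hess}u-2g=O(r^{-\delta})$, with all derivatives. Let $\Phi_t$ be the flow of $\frac12\nabla u$. Along it, $u$ grows like $e^{2t}$, so $e^{-3t}\Phi_t^*\varphi$ converges exponentially on the end. The limit is conical, and differs from $\varphi$ by $O(r^{-\delta})$ with all derivatives. ∎

**Theorem 7.4.** *Suppose that $k=3$, or that $k=4$ and the two $3$-spheres have equal volume. Then $M_k$ has an optimal rate $\nu\in(-3,0)$, and $\mathcal E((\nu+3)(\nu+4))\ne0$.*

*Proof.* Let $u$ be any invariant function with $\Delta u=7$ for which $\zeta=\zeta(u)$ decays polynomially. By (7.1), $[\zeta]=-3[\varphi]$ and $[*\zeta]=4[*\varphi]$.

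Orient the spheres by their calibrations. Each $3$-sphere then meets $S^4$ positively. If $v$ is the volume of the $3$-spheres and $\varpi$ is a Thom form of $S^4$, it follows that $[\varphi]=v[\varpi]$.

Suppose that $\zeta=O(r^s)$ with $s<-\frac72$. Since $H^2(\Sigma)=0$, radial integration gives $\zeta=-3v\varpi+d\sigma$ with $\sigma=O(r^{s+1})$. Stokes' theorem then yields
$$\int_M|\zeta|^2=-12\,v\operatorname{vol}(S^4)<0,$$
which is absurd.

So $\zeta$ has a non-zero homogeneous leading term, of order $\nu\in[-\frac72,0)$. Since $(\nu+3)(\nu+4)$ is an eigenvalue of the Hodge Laplacian of $\Sigma$, we have $\nu\ge-3$. If $\nu=-3$, the leading term is a non-zero harmonic $3$-form on $\Sigma$ representing $[\zeta]|_\Sigma=0$. Hence $\nu>-3$.

There are finitely many possible orders, so we may choose $u$ to minimise $\nu$. The leading term is then not of the form $\zeta(H)$. Otherwise, we could subtract from $u$ a harmonic function asymptotic to $H$ and lower the order. Lemma 7.2 now gives $\mathcal E((\nu+3)(\nu+4))\neq0$.

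The flow of $\nabla u$ shows that $M$ has rate $\nu$. If it had a smaller rate $\nu'$, which we may take non-critical and greater than $-3$, we could solve $\Delta u=7$ with $u=\frac12r^2+O(r^{\nu'+2})$. Averaging over $G$ would contradict the minimality of $\nu$. ∎

This gives a topological explanation for index bounds such as that of [SF24]. An associative sphere meets a coassociative sphere positively, and this prevents the scaling deformation from being square integrable.

## 8. Outlook

* **Other chains.** The restriction on the chain enters through the sector $\mathcal S$. The barrier does not cover five or more corners, nor four corners with $S^2$-edges at both ends, where the link would be $S^2\times S^4$. This agrees with the conjecture of Foscolo and Haskins, which leaves no nearly Kähler structures to serve as those links.

* **Moduli.** The fixed point argument gives existence but not uniqueness. If the volumes determine the metric, then letting one of them tend to zero should produce an AC $G_2$-space with a conical singularity over $\mathbb{CP}^3$ or $S^3\times S^3$.

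**Question.** *Is every AC $G_2$-manifold with one of these links among the $M_k$, and is it determined by its periods?*

## Appendix A. Cohomogeneity one formulae

We collect the facts used from [FH17, §§3–4] and [SF24, §§2, 4]. Let $t$ be arclength across the orbits of a $G$-invariant nearly Kähler structure. The functions $\lambda,\mu,w_1,w_2$ of those papers agree with ours up to signs, and $u_0,v_0$ are constant multiples of $x,y$. Together with two further functions $x_1,y_2$, they satisfy
$$\begin{gathered}\mu'=2\lambda x_1,\qquad(\lambda\mu)'=3\mu y_2,\qquad(\mu w_1)'=-3\kappa^2w_2,\qquad(\lambda\mu w_2)'=2\lambda^3w_1,\\ x_1^2=1+w_1^2-\kappa^2,\qquad y_2^2=1+w_2^2-\lambda^2,\qquad\kappa y_2-\lambda x_1=w_1w_2,\\ \lambda u_0'=-3v_0,\qquad v_0'=4\lambda u_0.\end{gathered}\tag{A.1}$$

Up to discrete symmetries, a structure that closes smoothly over $S^2$ or $S^3$ at $t=0$ is determined by a parameter $\mathfrak a>0$ or $\mathfrak b>0$. The leading terms are
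$$\begin{array}{c|cccccc}&\lambda&\mu&w_1&w_2&u_0&v_0\\\hline S^2&3t/2&\sqrt3\,\mathfrak at&\mathfrak a/(\sqrt3\,t)&t/2&\mathfrak a^2&3\mathfrak a^2t^2\\ S^3&\mathfrak b&2\mathfrak bt&t&-\mathfrak b/(3t)&2\mathfrak b^2t&-2\mathfrak b^3/3\end{array}\tag{A.2}$$

Invariant elements of $\mathcal E(12)$ correspond to regular solutions of the system of [SF24, §4] with $\Lambda=12$:
$$\begin{gathered}\xi'=3\chi/\lambda-6\lambda w_1h_1,\qquad\chi'=-4\lambda\xi-6\mu w_2f_2,\qquad(\mu^3h_1)'=-2\lambda\mu w_1\xi,\\ h_1=\frac{w_2\xi}{\lambda\mu}+\frac{w_1\chi}{\mu^2},\qquad f_2=-\frac{2w_2\xi}{\lambda\mu}-\frac{w_1\chi}{\mu^2}.\end{gathered}\tag{A.3}$$
The solution regular at $t=0$ is unique up to scale, with leading terms
$$(\xi,\chi,h_1)\sim\Big(6t,\,-12t^3,\,-\frac2{\sqrt3\,\mathfrak a}\Big)\ \text{ at } S^2,\qquad(\xi,\chi,h_1)\sim\Big(12t^2,\,8\mathfrak bt,\,-\frac{6t^2}{5\mathfrak b}\Big)\ \text{ at } S^3.\tag{A.4}$$
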